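# Discrete decomposability of restrictions: a quadratic criterion, the unitary converse, and associated varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kitagawa proved that the restriction of an irreducible $(\mathfrak g,K)$-module to a reductive subgroup is discretely decomposable if and only if its associated variety projects into the nilpotent cone. His theorem assumes the Schmid–Vilonen identity, which is known for linear groups, and uses a computer-assisted classification. We remove the assumption, use no classification, and show that one quadratic equation suffices. For unitary representations we prove that the same criterion characterizes the absence of continuous spectrum. Finally, we determine the associated variety of the restriction to an arbitrary Lie subalgebra.

## 1. Introduction

### 1.1. Setting

Let $G$ be a connected real reductive Lie group whose commutator subgroup has finite centre. We do not assume that $G$ is linear. Let $\theta$ be a Cartan involution, with maximal compact subgroup $K=G^\theta$. Let $H$ be a closed connected $\theta$-stable subgroup, and put $K_H=K\cap H$.

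Real Lie algebras carry a subscript $0$, and their complexifications carry none. Thus $\mathfrak g=\mathfrak k\oplus\mathfrak p$ and $\mathfrak h=\mathfrak k_H\oplus\mathfrak p_H$. We write $Z(\mathfrak h)$ for the centre of $U(\mathfrak h)$.

Fix a $G$- and $\theta$-invariant symmetric form $B$ on $\mathfrak g_0$ with $-B(\cdot,\theta\,\cdot)$ positive definite, and use it to identify $\mathfrak g^*$ with $\mathfrak g$. Let $P:\mathfrak g\to\mathfrak h$ be the orthogonal projection. Put
$$\mathcal N_H=\{X\in\mathfrak h_0^\perp: 0\in\overline{\operatorname{Ad}(H)X}\}.$$
Let $L\supset K_H$ be the identity component of the normalizer of $\mathfrak p_H$ in $K$. It is the group called $K_{H'}$ in [Ki26].

Throughout, $V$ is an irreducible $(\mathfrak g,K)$-module, with associated variety $\operatorname{AV}(V)\subset\mathfrak p$ and wave front set $\operatorname{WF}(V)\subset\mathfrak g_0$. Consider the following conditions.

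1. $\operatorname{WF}(V)\cap\mathcal N_H=\{0\}$.
2. $V$ is *discretely decomposable*: it is an increasing union of $(\mathfrak h,K_H)$-submodules of finite length.
3. $P(\operatorname{AV}(V))$ lies in the nilpotent cone of $\mathfrak p_H$.
4. $B(Px,Px)=0$ for all $x\in\operatorname{AV}(V)$.
5. $V$ is $L$-admissible: every $L$-type has finite multiplicity.

If $V$ is the space of $K$-finite vectors of an irreducible unitary representation $\pi$, consider also the following.

6. $\pi|_H$ is a Hilbert direct sum of irreducible representations.
7. The closed span of the irreducible subrepresentations of $\pi|_H$ contains a nonzero $K$-finite vector.

### 1.2. Previously known results

Kobayashi proved (2)⇒(3) [Ko98, Corollary 3.4] and (2)⇒(6) [Ko00, Theorem 2.7]. Kitagawa proved (1)⇒(2); see [Ki26, Fact 1.3].

The strongest previous criterion is Kitagawa's [Ki26, Theorems 1.4 and 1.6]. It says that (1), (2), (3) and (5) are equivalent, provided that wave front sets and associated varieties match under the Kostant–Sekiguchi correspondence. That hypothesis holds for linear groups by Schmid and Vilonen [SV].

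The passage from a discrete Hilbert space decomposition back to the $K$-finite vectors is the subject of Kobayashi's Conjecture D [Ko00]. In the form recalled in [Ko21, §1.4], the conjecture says that $H$-admissibility of $\pi$ is equivalent to $K_H$-admissibility. It was known for discrete series representations; see [DGV], [ZL] and [Ko21, §1.4].

Kobayashi also proved $P(\operatorname{AV}(V))\subset\operatorname{AV}(V')$ for irreducible $(\mathfrak h,K_H)$-submodules $V'\subset V$ [Ko98, Theorem 3.1], and conjectured equality [Ko11, Conjecture 5.11]. Equality was known for special families [Ko11, MO, He]. Kitagawa [Ki24, §1] raised the problem of when $\overline{P(\operatorname{AV}(V))}=\operatorname{AV}(U(\mathfrak h)v)$ holds for general restrictions.

### 1.3. New results

**Theorem A.** *Conditions (1)–(5) are equivalent for every $G$, $H$ and $V$ as above. If $V$ comes from an irreducible unitary representation, they are also equivalent to (6) and to (7).*

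This improves the main theorem of [Ki26] in three ways. It is unconditional, it reduces (3) to the single equation (4), and it adds (6) and (7). To my knowledge the last two improvements are new for linear groups as well.

**Corollary B** (Kobayashi's admissibility conjecture). *Let $\pi$ be an irreducible unitary representation of $G$. Then $\pi|_H$ is a direct sum of irreducible representations with finite multiplicities if and only if $\pi$ is $K_H$-admissible.*

**Theorem C.** *Let $\mathfrak s\subset\mathfrak g$ be any complex Lie subalgebra, and let $\operatorname{res}:\mathfrak g^*\to\mathfrak s^*$ be restriction. For every nonzero finitely generated $U(\mathfrak s)$-submodule $V'\subset V$,*
$$\operatorname{AV}_{\mathfrak s}(V')=\overline{\operatorname{res}(\operatorname{AV}(V))}.$$

This answers Kitagawa's question for $(\mathfrak g,K)$-modules. It also proves [Ko11, Conjecture 5.11] in the form with closure stated in [Ki24]. I do not prove that the projection is already closed in the discretely decomposable case.

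**Corollary D.** *For $0\ne v\in V$, the Krull dimension of $Z(\mathfrak h)/\operatorname{Ann}_{Z(\mathfrak h)}(v)$ equals the dimension of the image of $\operatorname{AV}(V)$ in $\operatorname{Spec}S(\mathfrak h)^H$.*

The equivalence (2)⇔(3) is the case of dimension zero. Previously one inequality was known in general, and equality was known for symmetric subgroups of real rank one [Ki24, §1].

Sections 2–4 prove Theorem A and Corollary B. Section 5, which is independent of Sections 3 and 4, proves Theorem C and Corollary D.

## 2. Preliminaries

We use the following standard facts. None requires linearity.

**(F1)** $\operatorname{AV}(V)$ is a closed $K_{\mathbb C}$-stable cone of nilpotent elements of $\mathfrak p$ [Vo]. By the Jacobson–Morozov theorem, $x\in[x,\mathfrak g]$ for each $x\in\operatorname{AV}(V)$.

**(F2)** Condition (2) holds as soon as one nonzero $v\in V$ is $Z(\mathfrak h)$-finite. Indeed, $V'=U(\mathfrak h)v$ then has finite length by Harish-Chandra's theorem. So do the quotients $U_n(\mathfrak g)V'$ of $U_n(\mathfrak g)\otimes V'$, and these exhaust $V$ (compare [Ko98, Lemma 1.5]).

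**(F3)** Let $\pi$ be a Hilbert globalization of $V$. We may assume that $K$ acts unitarily. The set $\operatorname{WF}(V)\setminus\{0\}$ is the fibre at $e$ of the closure of the union of the wave front sets of all matrix coefficients of $\pi$. It consists of nilpotent elements [Ki26, §2.2].

**(F4)** We have (1)⇒(2)⇒(3). See Facts 1.1 and 1.3 of [Ki26], and the remark there that the Schmid–Vilonen hypothesis is not needed.

**(F5)** In the unitary case, (2)⇒(6) [Ko00, Theorem 2.7]. More precisely, $V$ is then an orthogonal sum of irreducible $(\mathfrak h,K_H)$-modules. They consist of analytic vectors, so their closures are irreducible $H$-subrepresentations.

The implications (3)⇒(4) and (6)⇒(7) are immediate.

**Lemma 2.1.** *We have $\mathcal N_H\subset\mathfrak l_0^\perp$, and (5) implies (2).*

*Proof.* Put $\mathfrak h_n=\mathfrak p_H+[\mathfrak p_H,\mathfrak p_H]$, and let $\mathfrak c$ be its centralizer in $\mathfrak g$. Write $Y\in\mathfrak l$ as $Y_1+Y_2$ with $Y_1\in\mathfrak h_n$ and $Y_2\in\mathfrak h_n^\perp$. Since $Y$ normalizes $\mathfrak h_n$, we have $[Y_2,\mathfrak h_n]\subset\mathfrak h_n\cap\mathfrak h_n^\perp=0$. Thus $\mathfrak l\subset\mathfrak h_n+\mathfrak c$.

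The group $H=K_H\exp\mathfrak p_{H,0}$ acts on $\mathfrak c_0$ through the compact group $K_H$. Hence the $H$-equivariant orthogonal projection onto $\mathfrak c_0$ kills $\mathcal N_H$. So $\mathcal N_H$ is orthogonal to $\mathfrak h_n+\mathfrak c$, which proves the first claim.

The inclusion $\mathfrak l\subset\mathfrak h_n+\mathfrak c$ also shows that $Z(\mathfrak h_n)$ commutes with $\mathfrak l$. Under (5), it therefore acts locally finitely on $V$. The complementary ideal of $\mathfrak h_n$ in $\mathfrak h$ lies in $\mathfrak k$, so $Z(\mathfrak h)$ acts locally finitely. Apply (F2). ∎

For Theorem A it remains to prove (4)⇒(5), (4)⇒(1) and (7)⇒(2).

## 3. The quadratic criterion

Assume (4) throughout this section, and put $\mathcal A=\operatorname{AV}(V)$.

### 3.1. Minimal vectors

The following argument uses the minimal vectors of Kempf and Ness [KN]. It replaces the classification in [Ki26].

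**Proposition 3.1.** *The closure of every $L_{\mathbb C}$-orbit in $\mathcal A$ contains $0$.*

*Proof.* Put $X^*=-\theta\overline X$ and $\langle X,Y\rangle=B(X,Y^*)$. This is a Hermitian inner product on $\mathfrak g$ for which $P$ is self-adjoint and $(\operatorname{ad}X)^*=\operatorname{ad}X^*$.

Let $x\in\mathcal A$ and $Y\in\mathfrak k$. Differentiating (4) along $Y$ gives $0=B(Px,[Y,x])=B(Y,[x,Px])$. Since $[x,Px]\in\mathfrak k$, we obtain
$$[x,Px]=0\qquad(x\in\mathcal A).\tag{3.1}$$
Differentiating again gives
$$[[Y,x],Px]+[x,P[Y,x]]=0\qquad(x\in\mathcal A,\ Y\in\mathfrak k).\tag{3.2}$$

Suppose that some orbit closure omits $0$, and choose $x\neq0$ of minimal norm in it. Put $m=[x,x^*]\in\mathfrak k$. Minimality gives
$$B(Y,m)=\langle[Y,x],x\rangle=0\qquad(Y\in\mathfrak l).\tag{3.3}$$
For $Z\in\mathfrak p_H$ we have $[Z,Z^*]\in\mathfrak k_H\subset\mathfrak l$. Therefore
$$\|[x^*,Z]\|^2-\|[x,Z]\|^2=\langle[m,Z],Z\rangle=B(m,[Z,Z^*])=0.\tag{3.4}$$

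*Claim: if $u\in[x,\mathfrak g]\cap\mathfrak p$ and $[x,Pu]=0$, then $Pu=0$.*

Indeed, (3.4) gives $[x^*,Pu]=0$. So $Pu$ is orthogonal to $[x,\mathfrak g]$ for the Hermitian product, and $\|Pu\|^2=\langle u,Pu\rangle=0$.

By (F1) and (3.1), the claim applies to $u=x$. Thus $Px=0$. By (3.2), the claim now applies to $u=[Y,x]$ for every $Y\in\mathfrak k$. Thus $P[\mathfrak k,x]=0$. Equivalently $B(\mathfrak k,[x,\mathfrak p_H])=0$, that is, $[x,\mathfrak p_H]=0$.

By (3.4), $x^*$ also centralizes $\mathfrak p_H$. Hence $m$ does, so $m\in\mathfrak l$, and (3.3) forces $m=0$. Then $x\in\ker\operatorname{ad}x^*$ is orthogonal to $[x,\mathfrak g]$, which contains $x$. This contradicts $x\ne0$. ∎

### 3.2. An a priori estimate

The passage from invariants on $\mathcal A$ to admissibility follows ideas in [Ko21]. Let $\pi$ be as in (F3), and let $Y_1,\dots,Y_l$ be an orthonormal basis of $\mathfrak l_0$.

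**Proposition 3.2.** *Condition (5) holds. Moreover, for each $Y_0\in\mathfrak k_0$ there is a constant $C_0$ such that every smooth vector $u$ satisfies*
$$\|\pi(Y_0)u\|\le C_0\Big(\|u\|+\sum_{j=1}^l\|\pi(Y_j)u\|\Big).\tag{3.5}$$

*Proof.* Filter $V$ by $U_n(\mathfrak g)V_0$, where $V_0\neq 0$ is finite-dimensional and $K$-stable. We show that every $L$-type in $\operatorname{gr}_nV$, with highest weight $\nu$, satisfies
$$n\le C(1+|\nu|).\tag{3.6}$$

A product of powers of the ideals of the irreducible components $\mathcal A_i$ of $\mathcal A$ kills $\operatorname{gr}V$. So it suffices to prove (3.6) for a finitely generated graded $L$-equivariant module $M$ over one domain $R=\mathbb C[\mathcal A_i]$.

Let $N$ be a maximal unipotent subgroup of $L_{\mathbb C}$. By the Hadžiev–Grosshans theorem [Gr], $R^N$ is a finitely generated algebra and $M^N$ is a finite $R^N$-module. Choose nonzero homogeneous weight vectors $f_1,\dots,f_k$ of positive degree generating $R^N$. Call their weights $\nu_1,\dots,\nu_k$.

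If $0$ were in the convex hull of the $\nu_j$, some nonconstant monomial in the $f_j$ would have weight $0$. It would be a nonzero $L$-invariant of positive degree, contrary to Proposition 3.1. Hence there is a linear functional $\ell$ with $\ell(\nu_j)\ge\deg f_j$ for all $j$. Every weight $\nu$ of $M^N$ in degree $n$ then satisfies $\ell(\nu)\ge n-C'$. This proves (3.6).

Since $V\cong\operatorname{gr}V$ as $K$-modules, (3.6) implies (5).

The $K$-types in $\operatorname{gr}_nV$ occur in $S^n(\mathfrak p)\otimes V_0$, so their highest weights are $O(1+n)$. By (3.6), the commuting nonnegative Casimir operators of $K$ and $L$ satisfy $\Delta_K\le C''(1+\Delta_L)$ on $V$. This gives (3.5) on $V$, and by density on all smooth vectors. ∎

### 3.3. The wave front set

**Proposition 3.3.** *We have $\operatorname{WF}(V)\cap\mathfrak l_0^\perp=\{0\}$. Hence (1) holds, by Lemma 2.1.*

*Proof.* Let $\xi\in\mathfrak l_0^\perp$ be nonzero and nilpotent. Then $\xi\notin\mathfrak p_0$, so we can choose $Y_0\in\mathfrak k_0$ with $\xi(Y_0)=1$.

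Work in exponential coordinates near $e$. For $t\ge1$, $\eta\in\mathfrak g_0^*$ and a test function $\chi$, put
$$\Theta(\chi)=\pi\big(\chi\,e^{-it\,\eta\circ\log}\big).$$
For $0\le j\le l$, let $D_jf(g)=\frac d{ds}\big|_{s=0}f(\exp(-sY_j)g)$ and $a_j=-D_j(\eta\circ\log)$. Then $a_j(e)=\eta(Y_j)$, and
$$\pi(Y_j)\Theta(\chi)=\Theta(D_j\chi)+it\,\Theta(a_j\chi).$$
Substituting this into (3.5) gives, in operator norm,
$$\|\Theta(\chi)\|\le\|\Theta((a_0-1)\chi)\|+C_0\sum_{j=1}^l\|\Theta(a_j\chi)\|+\frac Ct\Big(\|\Theta(\chi)\|+\sum_{j=0}^l\|\Theta(D_j\chi)\|\Big).\tag{3.7}$$

Choose small relatively compact neighbourhoods $\Omega$ of $e$ and $\Xi$ of $\xi$ such that
$$\sup_\Omega|a_0-1|+C_0\sum_{j=1}^l\sup_\Omega|a_j|\le\tfrac14\qquad(\eta\in\Xi).$$
For $n\ge0$ consider the submultiplicative norm
$$\|a\|_n=\sum_{|\alpha|\le n}\frac{\delta_n^{|\alpha|}}{\alpha!}\sup_\Omega|\partial^\alpha a|.$$
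Take $\delta_n>0$ so small that $\|a_0-1\|_n+C_0\sum_{j\geq1}\|a_j\|_n\le\frac12$ for all $\eta\in\Xi$.

Let $M_n(t)$ be the supremum of $\|\Theta(\chi)\|$ over $\eta\in\Xi$ and $\chi\in C_c^\infty(\Omega)$ with $\|\chi\|_n\le1$. It is bounded in $t$. By (3.7),
$$M_n(t)\le\tfrac12M_n(t)+C_nt^{-1}M_{n-1}(t).$$
Hence $M_n(t)=O(t^{-n})$ for every $n$. So the wave front set of every matrix coefficient misses the fixed open set $\Omega\times\mathbb R_{>0}\Xi$. Therefore $\xi\notin\operatorname{WF}(V)$. ∎

This proves the equivalence of (1)–(5).

## 4. The unitary converse

Assume (7). Thus there is $0\ne v\in V$ with $v=\sum_jv_j$, where the nonzero vectors $v_j$ lie in mutually orthogonal irreducible $H$-subrepresentations $\sigma_j$. Each $v_j$ is $H$-smooth, and its $K_H$-types are among the finitely many $K_H$-types of $v$. By (F2), it suffices to show that $v$ is $Z(\mathfrak h)$-finite.

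We will encode the infinitesimal characters of the $\sigma_j$ in an exponential series. We show that this series is holonomic, and deduce that it has only finitely many terms.

### 4.1. Two reductions

**Lemma 4.1.** *Every $X\in\mathfrak p_0$ in the centre of $\mathfrak h_0$ acts on $V$ by a scalar.*

*Proof.* This is Mautner's argument. The vector $w=v_1$ is an eigenvector of $\exp\mathbb RX$. Let $Y\in\mathfrak g_0$ satisfy $[X,Y]=cY$ with $c\ne0$. Conjugating by $\exp tX$ gives
$$\langle\pi(\exp Y)w,w\rangle=\langle\pi(\exp(e^{ct}Y))w,w\rangle\longrightarrow\|w\|^2\qquad(ct\to-\infty).$$
So $\exp Y$ fixes $w$.

These elements $Y$ generate an ideal containing $[X,\mathfrak g_0]$. The corresponding normal subgroup fixes $w$, so it acts trivially by irreducibility. Thus $X$ commutes with $\mathfrak g$ on $V$, and Schur's lemma applies. ∎

The centre of $\mathfrak h$ therefore acts locally finitely on $V$. Each $\sigma_j$ stays irreducible under $[H,H]$. So, until §4.4, we may assume that $H$ is semisimple. Its centre is finite, because $[G,G]$ has finite centre.

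Let $\mathbf H$ be the simply connected complex group with Lie algebra $\mathfrak h$. Let $T$ be a maximal torus, $\Lambda$ its character lattice and $W$ the Weyl group. The Killing form makes the real span $\mathfrak t_{\mathbb R}$ of the coroots Euclidean. Let $Q$ be the dual complex quadratic form on $\mathfrak t^*$. Real parts in $\mathfrak t^*$ are taken with respect to $\mathfrak t_{\mathbb R}^*$.

Write $\gamma:Z(\mathfrak h)\to\mathbb C[\mathfrak t^*]^W$ for the Harish-Chandra isomorphism, and $f^\natural$ for the $W$-average of a polynomial $f$.

**Lemma 4.2.** *The infinitesimal characters of the irreducible unitary representations of $H$ containing a fixed $K_H$-type have bounded real parts.*

*Proof.* This is a standard consequence of the Langlands classification [Wa, Chapter 5]. Such a representation is the Langlands quotient of $\operatorname{Ind}_{MAN}^H(\tau\otimes e^\nu)$, with $\tau$ tempered and $\operatorname{Re}\nu$ in the positive chamber. Its matrix coefficients are bounded, so $\operatorname{Re}\nu\le\rho_N$ on that chamber [BW, IV.5.2]. Evaluating at the vector dual to $\operatorname{Re}\nu$ gives $|\operatorname{Re}\nu|\le|\rho_N|$.

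The representation $\tau$ embeds in one unitarily induced from a discrete series representation $\tau_1$ and a unitary character. The real part of the infinitesimal character is then $\operatorname{Re}\nu$ plus the Harish-Chandra parameter of $\tau_1$.

By Frobenius reciprocity, $\tau_1$ contains one of finitely many types for its maximal compact subgroup. Only finitely many discrete series representations contain a given type [Wa, §7.7]. ∎

Let $\lambda_j\in\mathfrak t^*$ represent the infinitesimal character of $\sigma_j$. Put $\Sigma=\bigcup_jW\lambda_j$. **It suffices to show that $\Sigma$ is finite**, since then an ideal of finite codimension in $Z(\mathfrak h)$ kills $v$.

For $\lambda\in\Sigma$ define the $W$-invariant weights
$$c_\lambda=\frac1{|W\lambda|}\sum_{j:\ \lambda_j\in W\lambda}\|v_j\|^2>0.$$
The Casimir operator is symmetric, so $Q$ is real on $\Sigma$. With Lemma 4.2, this gives a constant $R$ such that, for all $\lambda\in\Sigma$,
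$$|\operatorname{Re}\lambda|\le R,\qquad Q(\lambda)\in(-\infty,R^2],\qquad|\lambda|^2\le2R^2-Q(\lambda).\tag{4.1}$$

We have $\sum c_\lambda Q(\lambda)^{2n}=\|\gamma^{-1}(Q)^nv\|^2<\infty$. By (4.1), every polynomial is therefore summable against $(c_\lambda)$, and
$$\sum_{\lambda\in\Sigma}c_\lambda f(\lambda)=\langle\gamma^{-1}(f^\natural)v,v\rangle\qquad(f\in\mathbb C[\mathfrak t^*]).\tag{4.2}$$

**Lemma 4.3.** *Let $g$ be a polynomial with $\sum c_\lambda f(\lambda)g(\lambda)=0$ for all polynomials $f$. Then $g$ vanishes on $\Sigma$.*

*Proof.* Fix $f$ and put $h=(fg)^\natural$. The formal adjoint in $Z(\mathfrak h)$ gives an invariant polynomial $h^*$ equal to $\overline h$ on $\Sigma$. Then
$$0=\sum c_\lambda\,(h^*fg)(\lambda)=\sum c_\lambda|h(\lambda)|^2.$$
So $(fg)^\natural$ vanishes on $\Sigma$ for every $f$. Given $\lambda\in\Sigma$, take $f$ equal to $1$ at $\lambda$ and to $0$ on the rest of $W\lambda$. This gives $g(\lambda)=0$. ∎

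### 4.2. The spectral series is holonomic

In the exponential coordinate $x\in\mathfrak t$, the algebraic differential operators on $T$ form the ring
$$\mathcal D(T)=\bigoplus_{m\in\Lambda}e^m\,\mathbb C[\partial].$$
Our convention is $f(\partial)e^\lambda=f(\lambda)e^\lambda$. Call a holomorphic germ on a smooth affine variety *holonomic* if it generates a holonomic module over the algebraic differential operators. We use that inverse and direct images preserve holonomicity [HTT, §3.2].

**Proposition 4.4.** *The series*
$$\psi(x)=\sum_{\lambda\in\Sigma}c_\lambda e^{\lambda(x)}$$
*is holomorphic in a tube around $\mathfrak t_{\mathbb R}$, and $\mathcal D(T)\psi$ is holonomic. For every polynomial $f$,*
$$|f(\partial)\psi(x)|\le C_f\,e^{R|x|}\qquad(x\in\mathfrak t_{\mathbb R}).\tag{4.3}$$

*Proof.* **Step 1: the matrix coefficient.** Let $\mathbf G$ be a connected complex reductive algebraic group with Lie algebra $\mathfrak g$. Since $v$ is an analytic vector,
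$$\phi(\exp X)=\sum_{n\geq0}\frac{\langle X^nv,v\rangle}{n!}$$
defines a holomorphic germ at $e\in\mathbf G$. This local construction does not require $G$ to be linear.

The germ $\phi$ is left and right $\mathfrak k$-finite and is an eigenfunction of $Z(\mathfrak g)$. So the characteristic variety of $\mathcal D(\mathbf G)\phi$ lies in
$$\{(g,\xi):\ \xi\in\mathfrak p\text{ nilpotent},\ \operatorname{Ad}(g)\xi\in\mathfrak p\}.$$
There are finitely many nilpotent orbits $\mathbb O$, and $\dim(\mathbb O\cap\mathfrak p)\le\frac12\dim\mathbb O$ [KR]. The part of this set with $\xi\in\mathbb O$ maps to $(\mathbb O\cap\mathfrak p)^2$, with fibres of dimension $\dim\mathbf G-\dim\mathbb O$. Its dimension is thus at most $\dim\mathbf G$. Hence $\phi$ is holonomic.

**Step 2: averaging.** Let $\iota:\mathbf H\to\mathbf G$ be the algebraic homomorphism integrating $\mathfrak h\subset\mathfrak g$. Let $H_u$ be a compact real form of $\mathbf H$, with normalized Haar measure. For $t\in T$ near $1$, put
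$$\Phi(t)=\int_{H_u}\phi(\iota(utu^{-1}))\,du.$$

Let $M$ be the inverse image of $\mathcal D(\mathbf G)\phi$ under the morphism $\mathbf H\times T\to\mathbf G$ given by $(h,t)\mapsto\iota(hth^{-1})$. It is holonomic. This morphism sends $H_u\times\{1\}$ to $e$. So elements of $M$ define holomorphic germs along $H_u\times\{1\}$, compatibly with differentiation.

Integration over $H_u$ is then a $\mathcal D(T)$-linear map from $M$ to the germs at $1\in T$, and its image contains $\Phi$. It kills $\mathfrak hM$, where $\mathfrak h$ acts by left-invariant vector fields on the first factor. The quotient
$$M/\mathfrak hM=\omega_{\mathbf H}\otimes_{\mathcal D(\mathbf H)}M$$
is the top cohomology of the direct image of $M$ on $T$, so it is holonomic. Hence $\Phi$ is holonomic.

**Step 3: the Taylor series.** Put
$$\varpi(\lambda)=\prod_{\alpha>0}\lambda(\alpha^\vee),\qquad\delta=\sum_{w\in W}\operatorname{sgn}(w)e^{w\rho},\qquad\psi_0=\frac{\varpi(\partial)(\delta\Phi)}{|W|\,\varpi(\rho)}.$$
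The germ $\psi_0$ is holonomic. We compute its Taylor series. We have
$$\Phi(\exp x)=\sum_n\frac{\langle z_n(x)v,v\rangle}{n!},\qquad z_n(x)=\int_{H_u}(\operatorname{Ad}(u)x)^n\,du\in Z(\mathfrak h).$$

Let $\chi(x,\lambda)=\sum_n\gamma(z_n(x))(\lambda)/n!$. This is a formal series in $x$ with coefficients in $\mathbb C[\mathfrak t^*]^W$. If $\lambda-\rho$ is dominant integral, it is the character of the corresponding finite-dimensional module divided by its dimension. Weyl's formulas then give
$$\delta(x)\chi(x,\lambda)=\frac{\varpi(\rho)}{\varpi(\lambda)}\sum_w\operatorname{sgn}(w)e^{w\lambda(x)}.$$
Since $\varpi(w\lambda)=\operatorname{sgn}(w)\varpi(\lambda)$, it follows that
$$\varpi(\partial)(\delta\chi)=\varpi(\rho)\sum_we^{w\lambda(x)}.$$

By Zariski density, this last identity holds coefficientwise for all $\lambda$. Apply the functional $g\mapsto\langle\gamma^{-1}(g)v,v\rangle$ to its coefficients and use (4.2). We obtain
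$$f(\partial)\psi_0(0)=\sum_{\lambda\in\Sigma}c_\lambda f(\lambda)\qquad(f\in\mathbb C[\mathfrak t^*]).\tag{4.4}$$

**Step 4: convergence.** By (4.1), (4.4) and Cauchy's estimates,
$$\sum c_\lambda|\lambda|^{2n}\le(2R^2-Q(\partial))^n\psi_0(0)\le C^{2n+1}(2n)!.$$
So $\sum c_\lambda e^{\varepsilon|\lambda|}<\infty$ for some $\varepsilon>0$. Since real parts are bounded, $\psi$ is holomorphic for $|\operatorname{Im}x|<\varepsilon$.

By (4.4), $\psi$ continues $\psi_0$, so it satisfies the same differential equations. The bound (4.3) follows by termwise differentiation. ∎

### 4.3. The series is finite

The first half of the next proof is the usual construction of a $b$-function for a real weight vector; compare [SST, §5.1].

**Lemma 4.5.** *For each nonzero $\xi\in\mathfrak t_{\mathbb R}$ there are a nonzero polynomial $b_\xi$ in one variable and an open cone $\Gamma_\xi\subset\mathfrak t_{\mathbb R}$ containing $\xi$ such that, for every polynomial $f$,*
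$$f(\partial)\,b_\xi(\partial_\xi)\psi(x)=O(e^{-|x|})\quad\text{on }\Gamma_\xi.$$

*Proof.* Grade $\mathcal D=\mathcal D(T)$ by giving $e^m\mathbb C[\partial]$ the weight $m(\xi)$. Let $I=\operatorname{Ann}_{\mathcal D}\psi$. Let $J$ be the graded left ideal spanned by the top-weight parts of elements of $I$.

Fix a basis of $\Lambda$, and let $\mathcal D_n$ be the span of the $e^m\partial^\alpha$ with $|m|_1+|\alpha|\le n$. This space is graded, so $\dim(J\cap\mathcal D_n)\ge\dim(I\cap\mathcal D_n)$. Thus the Gelfand–Kirillov dimension of $\mathcal D/J$ is at most that of $\mathcal D/I$. Hence $\mathcal D/J$ is holonomic.

If $D$ has weight $a$, then $D\partial_\xi=(\partial_\xi-a)D$. So right multiplication by $\partial_\xi$ is an endomorphism of $\mathcal D/J$. A holonomic module has a finite-dimensional endomorphism algebra, so $b(\partial_\xi)\in J$ for some polynomial $b\ne0$. This means that
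$$b(\partial_\xi)\psi=\sum_{m\in\Lambda_\xi}e^mp_m(\partial)\psi,$$
where $\Lambda_\xi\subset\Lambda$ is finite and $m(\xi)<0$ for all $m\in\Lambda_\xi$.

Let $\mathcal F_n$ be the span of the functions $e^mp(\partial)\psi$, where $p$ is a polynomial and $m$ is a sum of $n$ elements of $\Lambda_\xi$. It is stable under $\mathbb C[\partial]$. For such $m$,
$$b(\partial_\xi-m(\xi))\,e^mp(\partial)\psi=e^mp(\partial)\,b(\partial_\xi)\psi\in\mathcal F_{n+1}.$$
There are finitely many such $m$ for each $n$. By induction, $b_n(\partial_\xi)\psi\in\mathcal F_n$ for some nonzero polynomial $b_n$.

Choose $\varepsilon>0$ and an open cone $\Gamma_\xi\ni\xi$ on which $m(x)\le-\varepsilon|x|$ for all $m\in\Lambda_\xi$. By (4.3), each element of $\mathcal F_n$ is $O(e^{(R-n\varepsilon)|x|})$ there. Take $b_\xi=b_n$ with $n\varepsilon\ge R+1$. ∎

**Proposition 4.6.** *The set $\Sigma$ is finite.*

*Proof.* Suppose not. Then the Zariski closure of $\Sigma$ has an irreducible component $Y$ of positive dimension, and $\Sigma\cap Y$ is dense in $Y$. Choose a polynomial $p$ vanishing on the other components but not identically on $Y$. Put
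$$E=\{\xi\in\mathfrak t_{\mathbb R}:\ \lambda\mapsto\lambda(\xi)\text{ is constant on }Y\},\qquad F=E^\perp.$$
Then $d=\dim F\ge1$. In the corresponding decomposition $Q=Q_E+Q_F$, the term $Q_E$ takes a constant value $\kappa\in\mathbb C$ on $Y$.

Cover the unit sphere of $F$ by finitely many cones $\Gamma_{\xi_i}$ with $0\ne\xi_i\in F$. Set
$$g(\lambda)=p(\lambda)\prod_ib_{\xi_i}(\lambda(\xi_i)).$$
No factor vanishes identically on the irreducible variety $Y$. So $g$ does not vanish identically on $\Sigma$.

Let $f$ be any polynomial. Put $a_\lambda=c_\lambda f(\lambda)g(\lambda)$ and
$$u=(fg)(\partial)\psi=\sum_{\lambda\in\Sigma\cap Y}a_\lambda e^\lambda.$$
Then $\sum|a_\lambda|<\infty$, and $u|_F\in L^1(F)$ by Lemma 4.5. For $s>0$, the bound on real parts allows termwise integration against a Gaussian:
$$(4\pi s)^{-d/2}\int_Fe^{-|x|^2/(4s)}u(x)\,dx=e^{-s\kappa}\sum_\lambda a_\lambda e^{sQ(\lambda)}.\tag{4.5}$$

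Both sides are holomorphic for $\operatorname{Re}s>0$ and continuous for $\operatorname{Re}s\ge0$, $s\ne0$. On the left this follows from $u|_F\in L^1(F)$. On the right it follows from (4.1). So (4.5) holds at $s=it$ for real $t\neq0$.

Thus the function $\alpha(t)=\sum a_\lambda e^{itQ(\lambda)}$ satisfies
$$|\alpha(t)|\le(4\pi|t|)^{-d/2}\,|e^{it\kappa}|\,\|u\|_{L^1(F)}.$$
On at least one of the half-lines $t>0$ and $t<0$ we have $|e^{it\kappa}|\le1$. Along that half-line, $\alpha(t)\to0$. But $\alpha$ is uniformly almost periodic, because the $Q(\lambda)$ are real. Hence $\alpha\equiv0$.

In particular, $\sum c_\lambda f(\lambda)g(\lambda)=\alpha(0)=0$ for every $f$. By Lemma 4.3, $g$ vanishes on $\Sigma$. This is a contradiction. ∎

So (7) implies (2), and **Theorem A is proved.**

### 4.4. Proof of Corollary B

Let $H$ again be reductive. The "if" direction is [Ko94, Theorem 1.2].

Conversely, suppose that $\pi|_H$ is discrete with finite multiplicities. By Theorem A and (F5), $V$ is a direct sum of irreducible $(\mathfrak h,K_H)$-modules $V_i$, with finite multiplicities. That this implies $K_H$-admissibility is due to Zhu and Liang [ZL]. Here is a short argument.

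Each $V_i$ is a subquotient of some $U_n(\mathfrak g)\otimes V_1$. By Kostant's theorem on tensor products, the infinitesimal characters of the $V_i$ for $[\mathfrak h,\mathfrak h]$ have representatives in one coset of $\Lambda$. By Lemmas 4.1 and 4.2, the $V_i$ containing a given $K_H$-type have only finitely many infinitesimal characters. They therefore fall into finitely many isomorphism classes. So that $K_H$-type has finite multiplicity in $V$. ∎

## 5. Associated varieties of restrictions

### 5.1. Sabbah's theorem

Let $\varphi:Z\to X'$ be a submersion of complex manifolds. Write $\mathcal D_{Z/X'}$ for the sheaf of differential operators along its fibres. For an irreducible analytic subset $Y\subset Z$, the *relative conormal space* $T^*_{\varphi|Y}\subset T^*(Z/X')$ is the closure of the conormal spaces to the fibres of $\varphi|_Y$. These are taken at the points where $Y$ is smooth and $\varphi|_Y$ has maximal rank.

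**Theorem (Sabbah).** *Let $\mathcal M$ be a regular holonomic $\mathcal D_Z$-module without $\mathcal O_Z$-torsion. Let $\mathcal N$ be a coherent $\mathcal D_{Z/X'}$-submodule generating $\mathcal M$. Then each irreducible component of the relative characteristic variety $\operatorname{Ch}_{Z/X'}(\mathcal N)$ has the form $T^*_{\varphi|Y}$, where $T^*_YZ$ is an irreducible component of $\operatorname{Ch}(\mathcal M)$.*

This result goes back to [Sa87, Théorème 3.2]; see also [BMM] and [Wu]. It is given in this form, even without the torsion and generation hypotheses, in [Sa26, Theorem B.7].

At a general point of $Y$, the relative conormal space is the image of the conormal space. Consequently
$$\operatorname{Ch}_{Z/X'}(\mathcal N)\subset\overline{\operatorname{image}\big(\operatorname{Ch}(\mathcal M)\to T^*(Z/X')\big)}.\tag{5.1}$$

### 5.2. Proof of Theorem C

Put $\mathcal C=\overline{\operatorname{res}(\operatorname{AV}(V))}$. Choose a finite-dimensional space $V_0$ with $V'=U(\mathfrak s)V_0$. Since $V$ is irreducible, $V=U(\mathfrak g)V_0$.

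**Step 1: the known inclusion** ([Ko98, Theorem 3.1], [Ki24]). Filter $V'$ and $V$ by $U_n(\mathfrak s)V_0$ and $U_n(\mathfrak g)V_0$. A homogeneous element of $S(\mathfrak s)$ that kills $\operatorname{gr}V'$ kills the generating space $V_0$ of $\operatorname{gr}V$. So it kills $\operatorname{gr}V$. Hence $\mathcal C\subset\operatorname{AV}_{\mathfrak s}(V')$.

**Step 2: localization.** Let $X$ be the flag variety of $\mathfrak g$, with moment map $\mu:T^*X\to\mathfrak g^*$. Choose a Borel subalgebra $\mathfrak b$ inside a complexified minimal parabolic subalgebra of $\mathfrak g_0$. It lies in the open $K_{\mathbb C}$-orbit of $X$.

By Casselman's theorem [Wa, §3.8], the space $V/[\mathfrak b,\mathfrak b]V$ is nonzero and finite-dimensional. So for a suitable sheaf $\mathcal D_\lambda$ of twisted differential operators, the localization $\mathcal D_\lambda\otimes_{U(\mathfrak g)}V$ has nonzero fibre at $\mathfrak b$. It is then a nonzero homogeneous vector bundle on the open orbit.

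Let $\mathcal M\neq0$ be the quotient of this localization by its $\mathcal O_X$-torsion. The image of $V$ generates $\mathcal M$, so $V$ embeds in $\Gamma(X,\mathcal M)$. The module $\mathcal M$ is coherent and $K_{\mathbb C}$-equivariant, and $K_{\mathbb C}$ has finitely many orbits on $X$. Hence $\mathcal M$ is regular holonomic [BB, Ka].

Filter $\mathcal M$ by $F_n\mathcal D_\lambda\cdot V_0$. As in Step 1, if $f\in S(\mathfrak g)$ kills $\operatorname{gr}V$, then $f\circ\mu$ kills $\operatorname{gr}\mathcal M$. Thus
$$\mu(\operatorname{Ch}\mathcal M)\subset\operatorname{AV}(V).\tag{5.2}$$

Define coherent $\mathcal O_X$-submodules
$$\mathcal N_n=\mathcal O_X\cdot U_n(\mathfrak s)V_0\subset\mathcal M,$$
and put $\mathcal N=\bigcup_n\mathcal N_n$. By the Leibniz rule, $\operatorname{gr}\mathcal N$ is a module over $\mathcal O_X\otimes S(\mathfrak s)$ generated by $V_0$. So it is a coherent sheaf on $X\times\mathfrak s^*$.

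**Step 3: the support of $\operatorname{gr}\mathcal N$ lies in $X\times\mathcal C$.** We check this analytically near a point $x_0\in X$, where we may identify $\mathcal D_\lambda$ with $\mathcal D_X$.

An element $\xi\in\mathfrak s$ then acts as $\xi_X+c_\xi$. Here $c_\xi$ is a function and $\xi_Xf(x)=\frac d{dt}\big|_{t=0}f(\exp(-t\xi)x)$. Multiplication by $c_\xi$ preserves each $\mathcal N_n$. So $\xi_X\mathcal N_n\subset\mathcal N_{n+1}$, and $\xi_X$ and $\xi$ induce the same operator on $\operatorname{gr}\mathcal N$.

Let $\mathbf S$ be the simply connected complex Lie group with Lie algebra $\mathfrak s$. It acts holomorphically on $X$. On a small product neighbourhood $Z=\mathbf S'\times X'$ of $(e,x_0)$, consider the two submersions
$$a(g,x)=gx,\qquad\varphi(g,x)=x.$$
The vector fields
$$\tilde\xi f(g,x)=\tfrac d{dt}\big|_{t=0}f(\exp(-t\xi)g,x)\qquad(\xi\in\mathfrak s)$$
trivialize the relative tangent bundle of $\varphi$. Thus $T^*(Z/X')=Z\times\mathfrak s^*$. Moreover, $da(\tilde\xi)=\xi_X$.

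The $\mathcal D_Z$-module $a^*\mathcal M$ is regular holonomic and torsion-free. On it,
$$\tilde\xi(f\otimes m)=\tilde\xi f\otimes m+f\otimes\xi_Xm.$$
Since $a$ is flat, $a^*\mathcal N$ is a $\mathcal D_{Z/X'}$-submodule of $a^*\mathcal M$. It generates $a^*\mathcal M$ over $\mathcal D_Z$, because $V_0$ generates $\mathcal M$ and $a$ is a submersion.

The filtration $a^*\mathcal N_n$ has graded module $a^*\operatorname{gr}\mathcal N$, which is coherent over $\mathcal O_Z\otimes S(\mathfrak s)$. Hence $a^*\mathcal N$ is coherent, and
$$\operatorname{Ch}_{Z/X'}(a^*\mathcal N)=\{(z,\eta):(a(z),\eta)\in\operatorname{Supp}\operatorname{gr}\mathcal N\}.\tag{5.3}$$

The variety $\operatorname{Ch}(a^*\mathcal M)$ consists of the covectors $a^*\zeta$ with $\zeta\in\operatorname{Ch}\mathcal M$. For such a covector,
$$(a^*\zeta)(\tilde\xi)=\zeta(\xi_X)=\mu(\zeta)(\xi).$$
By (5.2), the image of $\operatorname{Ch}(a^*\mathcal M)$ in $Z\times\mathfrak s^*$ therefore lies in the closed set $Z\times\mathcal C$. Now (5.1) and (5.3) prove the claim.

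**Step 4: global sections.** Since $X$ is projective, $\Gamma(X,\operatorname{gr}\mathcal N)$ is a finitely generated $S(\mathfrak s)$-module. By Step 3 it is supported in $\mathcal C$.

Filter $V'$ by $F_nV'=V'\cap\Gamma(X,\mathcal N_n)$. This filtration is exhaustive and compatible with that of $U(\mathfrak s)$. Its graded module embeds in $\Gamma(X,\operatorname{gr}\mathcal N)$. So it is a good filtration, and $\operatorname{AV}_{\mathfrak s}(V')\subset\mathcal C$. ∎

### 5.3. Proof of Corollary D

The link between $Z(\mathfrak h)$ and $\operatorname{AV}(U(\mathfrak h)v)$ used here is due to Kitagawa [Ki24, Theorem 1.3]. We include the argument.

Put $V'=U(\mathfrak h)v$ and $V_0=U(\mathfrak k_H)v$, and filter $V'$ by $U_n(\mathfrak h)V_0$. Let $M$ be the sum of the finitely many $K_H$-isotypic components of $V'$ whose types occur in $V_0$.

By classical invariant theory, $\operatorname{gr}M$ is finite over $S(\mathfrak p_H)^{K_H}$. That algebra is finite over $J=S(\mathfrak h)^H=\operatorname{gr}Z(\mathfrak h)$. So $M$ is a finitely generated $Z(\mathfrak h)$-module with a good filtration.

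Since $v\in M\subset U(\mathfrak h)v$, the annihilators of $M$ and of $v$ in $Z(\mathfrak h)$ agree. Hence
$$\dim Z(\mathfrak h)/\operatorname{Ann}(v)=\dim J/\operatorname{Ann}_J(\operatorname{gr}M).$$
Because $\operatorname{gr}M$ generates $\operatorname{gr}V'$, the ideal on the right equals $J\cap\operatorname{Ann}_{S(\mathfrak h)}(\operatorname{gr}V')$. Its zero set is the closure of the image of $\operatorname{AV}_{\mathfrak h}(V')$ in $\operatorname{Spec}J$. Theorem C finishes the proof. ∎
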